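\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\ex}{\mathrm{ex}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\rank}{rank}

\title{The Tur\'an number of the Cartesian product of three or more trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Wang and Yang proved that the Cartesian product of two nontrivial trees has
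Tur\'an number $\Theta(n^{3/2})$. A product of $d$ trees is $d$-degenerate,
so the natural extension of their theorem is the bound $O(n^{2-1/d})$. We
show that this extension is false for every $d\ge3$: there are products of
$d$ trees of height at most two with Tur\'an number
$\Omega(n^{2-1/(d+1)-\eps})$, for any given $\eps>0$. Large degrees are not
needed for the failure. The bound $O(n^{2-1/d})$ fails for \emph{every}
product of $d$ large trees of bounded degree in which three factors have a
positive proportion of leaves. In particular, the conjecture of Brada\v{c},
Janzer, Sudakov and Tomon on the $d$-dimensional grid becomes false if a
small proportion of pendant leaves is attached to three of the paths. The
bounded-degree result comes from a general criterion for improving the
probabilistic lower bound, which also gives an explicit $2$-degenerate
bipartite graph of maximum degree five with Tur\'an number
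$\Omega(n^{3/2+\eps})$ for some $\eps>0$. The host graphs are random samples
from tensor powers of inner-product graphs over finite fields.
\end{abstract}

\section{Introduction}
The \emph{Tur\'an number} $\ex(n,H)$ is the largest size of an $n$-vertex
graph with no subgraph isomorphic to $H$. Its asymptotics are given by the
Erd\H{o}s--Stone--Simonovits theorem~\cite{ES1966,ES1946} unless $H$ is
bipartite. In the bipartite case $\ex(n,H)$ is polynomially smaller than
$n^2$~\cite{KST54}, and the main problem is to relate its exponent to the
structure of $H$; we refer to~\cite{FS2013} for the history.

A graph is \emph{$r$-degenerate} if its vertices can be ordered so that each
has at most $r$ earlier neighbours. For almost sixty years, work on upper
bounds was guided by the following prediction.

\begin{conj}[Erd\H{o}s~\cite{Erdos1967}]\label{conj:erdos}
Every $r$-degenerate bipartite graph $H$ satisfies
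$\ex(n,H)=O_H(n^{2-1/r})$.
\end{conj}

F\"uredi~\cite{Furedi1991} verified this when the degrees in one colour class
are at most $r$. Alon, Krivelevich and Sudakov~\cite{AKS2003} reproved his
theorem and obtained the general estimate $O_H(n^{2-1/(4r)})$, and further
cases were settled in~\cite{GJN2022,JL2023}. In 2026,
OpenAI~\cite{OpenAI2026} announced a $2$-degenerate bipartite graph with
$\ex(n,H)=\Omega(n^{3/2+\eps})$ for some $\eps>0$. So the conjecture is false
in general, and Wang and Yang~\cite{WY2026} pointed to the problem that
remains: to find out which natural classes of degenerate graphs obey it.

Products of trees form one such class. The \emph{Cartesian product}
$T_1\Box\cdots\Box T_d$ has vertex set $V(T_1)\times\cdots\times V(T_d)$, and
two vertices are adjacent if they are adjacent in one coordinate and equal in
all the others. If the factors are trees, the product is bipartite, and
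rooting each factor shows that it is $d$-degenerate. Brada\v{c}, Janzer,
Sudakov and Tomon~\cite{BJST2023} proved the bound $O(n^{3/2})$ for the
product of a tree and a path, and made two conjectures. The first, that the
same holds for any two trees, was proved by Wang and Yang~\cite{WY2026} by
means of their star-flip embedding. The second concerns higher dimensions.

\begin{conj}[Brada\v{c}, Janzer, Sudakov and Tomon~\cite{BJST2023}]
\label{conj:grid}
If $H$ is the Cartesian product of $d$ paths, then
$\ex(n,H)=O_H(n^{2-1/d})$.
\end{conj}

The common extension of Conjecture~\ref{conj:grid} and the theorem of Wang and
Yang would be the bound $O(n^{2-1/d})$ for all products of $d$ trees. There is
good reason to expect it. Such products satisfy Sidorenko's
conjecture~\cite{KLL2016}, so every host graph contains at least as many
homomorphic copies of them as a random graph of the same density. We show
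that the extension nevertheless fails in every dimension $d\ge3$, and by a
wide margin. Let $S_b$ be the star with $b$ leaves, and let $T_b$ be the tree
of height two in which the root and each of its children have $b$ children.

\begin{theorem}\label{thm:main}
For every $d\ge3$ and $\eps>0$ there is an integer $b$ such that
\[
\ex\bigl(n,\;T_b\Box T_b\Box
\underbrace{S_b\Box\cdots\Box S_b}_{d-2}\bigr)
=\Omega\bigl(n^{2-\frac1{d+1}-\eps}\bigr).
\]
\end{theorem}

Together with~\cite{WY2026}, this decides in which dimensions the bound
holds: \emph{all products of $d$ trees have Tur\'an number $O(n^{2-1/d})$ if
and only if $d\le2$}. For example, multiplying $T_b\Box T_b$ by one star
raises the exponent from $3/2$ to at least $7/4-\eps$, whereas degeneracy
suggests $5/3$.

The trees in Theorem~\ref{thm:main} have very large degrees. Our second result
shows that the failure is not caused by this, and that it occurs for a very
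broad range of factors.

\begin{theorem}\label{thm:leaves}
For all $d\ge3$, $D\ge2$ and $\theta>0$ there are $\eps>0$ and $n_0$ with the
following property. Let $H$ be a Cartesian product of $d$ trees, each with at
least $n_0$ vertices and maximum degree at most $D$. Suppose that in each of
three factors at least a $\theta$-proportion of the vertices are leaves. Then
$\ex(n,H)=\Omega(n^{2-1/d+\eps})$.
\end{theorem}

This applies to three large complete binary trees and to three long combs. It
also shows how little room there is in Conjecture~\ref{conj:grid}. Fix
$\delta>0$, take $d$ sufficiently long paths, and in three of them attach a
pendant leaf to a $\delta$-proportion of the vertices. The product then
violates the conjectured bound.

To see what changes between two factors and three, recall that a star flip
joins a new vertex to vertices that already have a common neighbour. In a
product of three rooted trees, the three lower neighbours of a vertex have
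common neighbours in pairs, but their only common neighbour is the vertex
itself. A copy of the lower part of the product must therefore satisfy an
additional condition if it is to be extended. We give this situation a name.

\begin{defn}[Open sets]
Let $F$ be a subgraph of $H$. A set of vertices of $F$ is \emph{open} if it
has a common neighbour in $H$ but none in $F$.
\end{defn}

Write $v(F)$ and $e(F)$ for the numbers of vertices and edges of $F$. For
large $F\subseteq H$, the usual random construction gives a lower bound for
$\ex(n,H)$ with exponent about $2-v(F)/e(F)$. Linearly many open sets improve
this exponent by an amount that does not shrink as $F$ grows.

\begin{theorem}\label{thm:open}
For all $\Delta\ge3$ and $\theta>0$ there is $\eps>0$ with the following
property. Let $j\in\{2,3\}$, let $H$ be bipartite, and let $F$ be a nonempty
$K_{2,j}$-free subgraph of $H$ with maximum degree at most $\Delta$. If one
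colour class of $H$ contains at least $\theta v(F)$ pairwise disjoint open
sets of size $j$, then
\[
\ex(n,H)=\Omega(n^{2-1/K}),\qquad\text{where}\quad K=\frac{e(F)}{v(F)}+\eps.
\]
\end{theorem}

Theorem~\ref{thm:leaves} follows from the case $j=3$. The case $j=2$ yields a
counterexample to Conjecture~\ref{conj:erdos} that can be written down in a few
lines.

\begin{corollary}\label{cor:five}
There are $\eps>0$ and a $2$-degenerate $C_4$-free bipartite graph $H$ of
maximum degree five such that $\ex(n,H)=\Omega(n^{3/2+\eps})$.
\end{corollary}

Our results do not decide Conjecture~\ref{conj:grid} itself, since a path has
only two leaves. We also do not prove an upper bound matching
Theorem~\ref{thm:main}.

All the proofs start from a fixed graph in which certain tuples of vertices
have no common neighbour for a linear-algebraic reason. For instance, if
vectors over $\F_2$ are joined when their inner product is $1$, then three
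vectors with sum zero have no common neighbour. We show that avoiding such
tuples makes copies of a suitable subgraph of $H$ rarer. In
Theorem~\ref{thm:main} the cost per vertex is as large as that of one
additional edge. A tensor power amplifies the deficit, and a random sample of
its vertices is then $H$-free.

Several ingredients have antecedents. Tensor powers were used for upper bounds
on Tur\'an numbers in~\cite{BJST2023}. We understand that the construction
in~\cite{OpenAI2026} also samples vertices from a high-dimensional graph, and
we claim no novelty for the sampling step. The count in
Section~\ref{sec:main} is in the spirit of the homomorphism bounds of
Kahn~\cite{Kahn2001} and of Galvin and Tetali~\cite{GT2004}. The expansion in
Section~\ref{sec:open} is an elementary form of the polymer
method~\cite{KP1986}, and resembles the one in Lov\'asz's local version of
Sidorenko's conjecture~\cite{Lovasz2011}. No result from these papers is
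needed in the proofs.

Section~\ref{sec:host} describes the host graphs. Theorem~\ref{thm:main} is
proved in Section~\ref{sec:main} and Theorem~\ref{thm:open} in
Section~\ref{sec:open}. Section~\ref{sec:applications} contains the deductions
of Theorem~\ref{thm:leaves} and Corollary~\ref{cor:five}.

\section{The random host graph}\label{sec:host}

\subsection{Sampling from a tensor power}
Let $\Gamma$ be a graph on a finite set $\Omega$, with loops allowed, in which
every vertex has exactly $p|\Omega|$ neighbours, where $0<p<1$. Fix a real
number $K\ge1$.

\begin{defn}\label{def:host}
Given $n$, put $k=\lfloor K^{-1}\log_{1/p}n\rfloor$. Give each element of $[n]$
an independent uniformly random label in $\Omega^k$. The graph
$G=G(\Gamma,K,n)$ has vertex set $[n]$, and two distinct vertices are adjacent
if their labels are adjacent in $\Gamma$ in each of the $k$ coordinates.
\end{defn}

For a map $\psi:W\to[n]$ and $h\in[k]$, let $\psi_h(w)\in\Omega$ be the $h$th
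coordinate of the label of $\psi(w)$. If $\psi$ is an embedding of $H$ in $G$,
then every $\psi_h$ is a homomorphism from $H$ to $\Gamma$. A \emph{pattern}
on a finite set $W$ is a set $\cA\subseteq\Omega^W$, and its \emph{density} is
$\mu(\cA)=|\cA|/|\Omega|^{|W|}$.

\begin{lemma}\label{lem:sample}
Fix a pattern $\cA$ on $W$ and a number $f\in(0,1]$. Suppose that
$2\mu(\cA)^f<p^{K|W|}$, or that $f=1$ and $\mu(\cA)<p^{K|W|}$. Then, with
probability tending to $1$ as $n\to\infty$, both of the following hold.
\begin{enumerate}[(i)]
\item $e(G)\ge\frac15n^{2-1/K}$.
\item For every injective $\psi:W\to[n]$, fewer than $fk$ indices $h$ satisfy
$\psi_h\in\cA$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each pair is an edge with probability $p^k\ge n^{-1/K}$. As $\Gamma$ is
regular, these events are pairwise independent. The variance of $e(G)$ is
therefore at most its mean, and Chebyshev's inequality gives~(i).

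For a fixed injective $\psi$, the maps $\psi_1,\ldots,\psi_k$ are independent
and uniform on $\Omega^W$. So at least $fk$ of them lie in $\cA$ with
probability at most $\rho^k$, where $\rho=2\mu(\cA)^f$ in the first case and
$\rho=\mu(\cA)$ in the second. There are at most
$n^{|W|}\le p^{-K|W|(k+1)}$ choices of $\psi$. Since $\rho<p^{K|W|}$ and
$k\to\infty$, the union bound gives~(ii).
\end{proof}

\subsection{Inner-product graphs}
Let $q$ be a prime, let $\Sigma$ be a nonempty subset of
$\F_q^*=\F_q\setminus\{0\}$, and let $N\ge2$. Throughout the paper we write
\[
V=\F_q^N\qquad\text{and}\qquad M=|V|=q^N,
\]
and $\ip{\cdot}{\cdot}$ is the standard bilinear form on $V$.

\begin{defn}
The graph $\Gamma(q,N,\Sigma)$ has vertex set $\Omega=V\setminus\{0\}$, and
$x,y$ are adjacent if $\ip xy\in\Sigma$.
\end{defn}

This graph is regular, with $p=\frac{|\Sigma|}{q}\cdot\frac{M}{M-1}$. It is
convenient to compute with uniformly random vectors in $V$, allowing zero. If
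$\Phi:W\to V$ is uniformly random and $\cA$ is a pattern on $W$, then
\begin{equation}\label{eq:convert}
\mu(\cA)=\Bigl(\frac{M}{M-1}\Bigr)^{|W|}\Pr(\Phi\in\cA).
\end{equation}
We shall also use the fact that $r$ independent uniform vectors in $V$ are
linearly dependent with probability at most $q^r/M$.

\begin{lemma}\label{lem:forbidden}
Suppose that $x_j=\lambda_1x_1+\cdots+\lambda_{j-1}x_{j-1}$ and that the set
$\lambda_1\Sigma+\cdots+\lambda_{j-1}\Sigma$ is disjoint from $\Sigma$. Then
$x_1,\ldots,x_j$ have no common neighbour in $\Gamma(q,N,\Sigma)$.
\end{lemma}

\begin{proof}
For a common neighbour $y$, the element
$\ip{x_j}{y}=\sum_{i<j}\lambda_i\ip{x_i}{y}$ would lie in both sets.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}
Fix $d\ge3$ and $1\le K<d+1$. Choose $\eps<1/4$, the reciprocal of a positive
integer, so small that
\begin{equation}\label{eq:eps}
K<(1-\eps)\bigl((1-\eps)(d+1-4\eps)-\eps\bigr).
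\end{equation}
Then choose integers $m$, $N$ and $b$ in this order, each sufficiently large
in terms of all earlier parameters, such that $\ell=\eps m$ and $g=b/m$ are
integers. In this section $\Gamma=\Gamma(2,N,\{1\})$, so $1/2\le p<1$. Let
\[
H=T_b\Box T_b\Box S_{b^2}\Box\cdots\Box S_{b^2},
\]
with $d-2$ star factors. We shall prove that $\ex(n,H)=\Omega(n^{2-1/K})$.
This suffices, because $T_b\subseteq T_{b^2}$ and $K$ can be arbitrarily close
to $d+1$.

\subsection{Cells and blocks}
Denote the root of $T_b$ and the centre of $S_{b^2}$ by $o$. The children of
the root of $T_b$ are $i\in[b]$, and the children of $i$ are $i\alpha$ with
$\alpha\in[b]$. The leaves of the star are the elements of $[b^2]$. For
$a=(a_3,\ldots,a_d)\in[b^2]^{d-2}$, let $a^t$ be obtained from $a$ by replacing
$a_t$ with $o$.

A \emph{cell} is a triple $(i,j,a)\in[b]\times[b]\times[b^2]^{d-2}$. There are
$R=b^{2d-2}$ cells. With a cell and $\alpha,\beta\in[b]$ we associate the
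vertices
\[
u=(i,j,a),\qquad x_\alpha=(i\alpha,j,a),\qquad x'_\beta=(i,j\beta,a),\qquad
z_{\alpha\beta}=(i\alpha,j\beta,a^3),
\]
and the sets
\begin{align*}
P_\alpha&=\{(i\alpha,o,a)\}\cup\{(i\alpha,j,a^t):3\le t\le d\},\\
P'_\beta&=\{(o,j\beta,a)\}\cup\{(i,j\beta,a^t):3\le t\le d\}.
\end{align*}
Within a cell, the sets $\{u\}$, $P_\alpha$ and $P'_\beta$ are pairwise
disjoint. The vertex $x_\alpha$ is adjacent to the $d$ vertices of
$\{u\}\cup P_\alpha$, and $x'_\beta$ to those of $\{u\}\cup P'_\beta$.
Moreover, $(i\alpha,j\beta,a)$ is a common neighbour of $x_\alpha$, $x'_\beta$
and $z_{\alpha\beta}$. By Lemma~\ref{lem:forbidden}, every homomorphism
$\phi:H\to\Gamma$ satisfies
\begin{equation}\label{eq:sumfree}
\phi(x_\alpha)+\phi(x'_\beta)\ne\phi(z_{\alpha\beta}).
\end{equation}

Call the vertices $x_\alpha$ and $x'_\beta$ of all cells \emph{main vertices}.
Each belongs to exactly one cell, so there are $2bR$ of them. The vertices $u$
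and $z_{\alpha\beta}$ and the members of $P_\alpha$ and $P'_\beta$, over all
cells, form the \emph{frame}. The frame contains no main vertex, and it has
$4R+2(d-2)R/b\le2dR$ elements. Let $W$ consist of the main vertices and the
frame. Then
\begin{equation}\label{eq:W}
2bR\le|W|\le2(b+d)R.
\end{equation}

Partition $[b]$ into $g$ \emph{groups} of size $m$. A \emph{block} consists of
a cell and an ordered pair $(I,J)$ of groups. When a labelling of the frame by
vectors in $V$ is given, we use the same symbol for a frame vertex and its
label.

\begin{defn}
A block is \emph{good} for a labelling of the frame if the following hold.
\begin{enumerate}[(G1)]
\item The $1+2m(d-1)$ labels of $u$, of the vertices in $P_\alpha$ with
$\alpha\in I$, and of the vertices in $P'_\beta$ with $\beta\in J$ are linearly
independent.
\item Whenever $I'\subseteq I$ and $J'\subseteq J$ have size $\ell$, at least
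$\ell^2/4$ pairs $(\alpha,\beta)\in I'\times J'$ satisfy
$\ip{z_{\alpha\beta}}{u}=0$.
\end{enumerate}
\end{defn}

The possible images of $x_\alpha$ and $x'_\beta$ lie in the sets
\[
L_\alpha=\{x\in V:\ip xw=1\text{ for all }w\in\{u\}\cup P_\alpha\},\quad
L'_\beta=\{x\in V:\ip xw=1\text{ for all }w\in\{u\}\cup P'_\beta\}.
\]
In a good block these are affine subspaces of codimension $d$. The next lemma
shows that~\eqref{eq:sumfree} acts like one further linear equation. Put
\[
\kappa=2^{-2m(d+1-4\eps)}.
\]

\begin{lemma}\label{lem:block}
Consider a good block with groups $I,J$. Let $X_\alpha\subseteq L_\alpha$ for
$\alpha\in I$ and $Y_\beta\subseteq L'_\beta$ for $\beta\in J$. Suppose that
$X_\alpha+z_{\alpha\beta}$ is disjoint from $Y_\beta$ for all
$(\alpha,\beta)\in I\times J$. Then
\[
\prod_{\alpha\in I}\frac{|X_\alpha|}{M}\prod_{\beta\in J}\frac{|Y_\beta|}{M}
\le\kappa.
\]
\end{lemma}

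\begin{proof}
Write $\delta_\alpha=|X_\alpha|/|L_\alpha|$ and
$\delta'_\beta=|Y_\beta|/|L'_\beta|$, and define
\begin{align*}
\Lambda_{\alpha\beta}&=\{x\in L_\alpha:\ip{x+z_{\alpha\beta}}{w}=1
\text{ for all }w\in P'_\beta\},\\
\Lambda'_{\alpha\beta}&=\{x\in L'_\beta:\ip{x+z_{\alpha\beta}}{w}=1
\text{ for all }w\in P_\alpha\}.
\end{align*}
These sets are nonempty by (G1). Let $\sigma_{\alpha\beta}$ be the proportion
of $\Lambda_{\alpha\beta}$ that lies in $X_\alpha$, and let
$\sigma'_{\alpha\beta}$ be the proportion of $\Lambda'_{\alpha\beta}$ that lies
in $Y_\beta$. If $\ip{z_{\alpha\beta}}{u}=0$, then translation by
$z_{\alpha\beta}$ is a bijection from $\Lambda_{\alpha\beta}$ to
$\Lambda'_{\alpha\beta}$. The disjointness assumption then gives
\begin{equation}\label{eq:sigma}
\sigma_{\alpha\beta}+\sigma'_{\alpha\beta}\le1.
\end{equation}

Fix $\alpha\in I$ and choose $x\in L_\alpha$ uniformly. By (G1), the events
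$x\in\Lambda_{\alpha\beta}$ for $\beta\in J$ are independent, and each has
probability $2^{1-d}$. The functions
$\chi_\beta=2^{d-1}\mathbf 1_{\Lambda_{\alpha\beta}}-1$ are thus orthogonal.
They satisfy $\E\chi_\beta^2\le2^{d-1}$ and
$\E[\mathbf 1_{X_\alpha}\chi_\beta]=\sigma_{\alpha\beta}-\delta_\alpha$. By
Bessel's inequality,
\[
\sum_{\beta\in J}(\sigma_{\alpha\beta}-\delta_\alpha)^2\le2^{d-1}.
\]
Hence $|\sigma_{\alpha\beta}-\delta_\alpha|>\eps$ for at most $2^{d-1}/\eps^2$
values of $\beta$. In the same way, for each $\beta$ there are at most
$2^{d-1}/\eps^2$ values of $\alpha$ with
$|\sigma'_{\alpha\beta}-\delta'_\beta|>\eps$.

Let $I'$ consist of $\ell$ indices with the largest values of $\delta_\alpha$,
and define $J'$ similarly. The two kinds of exception above account for at
most $2^d\ell/\eps^2$ pairs in $I'\times J'$. This is less than $\ell^2/4$,
since $m$ is large. By (G2) and~\eqref{eq:sigma}, some
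$(\alpha_0,\beta_0)\in I'\times J'$ satisfies
$\delta_{\alpha_0}+\delta'_{\beta_0}\le1+2\eps$. We have
$\delta_\alpha\le\delta_{\alpha_0}$ for $\alpha\in I\setminus I'$ and
$\delta'_\beta\le\delta'_{\beta_0}$ for $\beta\in J\setminus J'$. Using
$1+2\eps\le2^{3\eps}$, we obtain
\[
\prod_{\alpha\in I}\delta_\alpha\prod_{\beta\in J}\delta'_\beta
\le(\delta_{\alpha_0}\delta'_{\beta_0})^{m-\ell}
\le\Bigl(\frac{1+2\eps}{2}\Bigr)^{2(1-\eps)m}
\le2^{-2m(1-4\eps)}.
\]
Since $|L_\alpha|=|L'_\beta|=2^{-d}M$, the lemma follows.
\end{proof}

\subsection{Counting extendable labellings}
Let $\cA$ be the pattern on $W$ consisting of the maps that extend to a
homomorphism $H\to\Gamma$ and for which at least a $(1-\eps)$-proportion of all
blocks are good.

\begin{lemma}\label{lem:count}
We have $2\mu(\cA)^{1-\eps}<p^{K|W|}$.
\end{lemma}

\begin{proof}
Fix a labelling of the frame, and label the main vertices independently and
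uniformly from $V$. Consider one cell. Denote the random labels of $x_\alpha$
and $x'_\beta$ by $\xi_\alpha$ and $\xi'_\beta$. Let $\pi$ be the probability
that $\xi_\alpha\in L_\alpha$, $\xi'_\beta\in L'_\beta$ and
$\xi_\alpha+\xi'_\beta\ne z_{\alpha\beta}$ for all $\alpha,\beta\in[b]$.

For $\xi=(\xi_1,\ldots,\xi_b)$ and a group $J$, put
\[
Y_\beta(\xi)=L'_\beta\setminus\{\xi_\alpha+z_{\alpha\beta}:\alpha\in[b]\},
\qquad
f_J(\xi)=\mathbf 1_{\{\xi\in L_1\times\cdots\times L_b\}}
\prod_{\beta\in J}\frac{|Y_\beta(\xi)|}{M}.
\]
There are $g$ groups, so H\"older's inequality gives
\begin{equation}\label{eq:holder}
\pi=\E\prod_Jf_J\le\prod_J\bigl(\E f_J^{\,g}\bigr)^{1/g}.
\end{equation}

Fix $J$, and let $n_J$ be the number of groups $I$ for which the block $(I,J)$
of this cell is good. The tuple $(Y_\beta(\xi))_{\beta\in J}$ has at most
$2^{mM}$ possible values. If it equals $(Y_\beta)_{\beta\in J}$ and
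$f_J(\xi)\neq0$, then each $\xi_\alpha$ lies in
\[
X_\alpha=\{x\in L_\alpha:x+z_{\alpha\beta}\notin Y_\beta
\text{ for all }\beta\in J\}.
\]
The contribution of this value to $\E f_J^{\,g}$ is therefore at most
\[
\prod_{\alpha\in[b]}\frac{|X_\alpha|}{M}
\prod_{\beta\in J}\Bigl(\frac{|Y_\beta|}{M}\Bigr)^{g}
=\prod_I\Bigl(\prod_{\alpha\in I}\frac{|X_\alpha|}{M}
\prod_{\beta\in J}\frac{|Y_\beta|}{M}\Bigr)\le\kappa^{n_J}.
\]
Here we used Lemma~\ref{lem:block} for the good blocks and the bound $1$ for
the others. By~\eqref{eq:holder},
$\pi\le2^{mM}\kappa^{\sum_Jn_J/g}$.

Different cells have disjoint sets of main vertices, so these probabilities
multiply. There are $Rg^2$ blocks in all. If at least $(1-\eps)Rg^2$ are good,
then the labelling extends to a homomorphism of $H$ with probability at most
$2^{mMR}\kappa^{(1-\eps)Rg}$. As $N$ is large, $M/(M-1)\le2^\eps$. Averaging
over the frame and using~\eqref{eq:convert}, we find that
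\[
\mu(\cA)\le2^{\,\eps|W|+mMR-2bR(1-\eps)(d+1-4\eps)}.
\]
By~\eqref{eq:W}, the exponent divided by $|W|$ tends to
$\eps-(1-\eps)(d+1-4\eps)$ as $b\to\infty$ with $m$ and $N$ fixed. Hence, for
large $b$, \eqref{eq:eps} gives
$2\mu(\cA)^{1-\eps}<2^{-K|W|}\le p^{K|W|}$.
\end{proof}

\subsection{Most blocks are good}
It remains to show that an embedding cannot avoid the pattern $\cA$ by
labelling the frame degenerately. The frame is small compared with $W$, so we
treat it by separate applications of Lemma~\ref{lem:sample}.

\begin{lemma}\label{lem:good}
With probability tending to $1$, every embedding $\psi$ of $H$ in
$G(\Gamma,K,n)$ satisfies $\psi_h|_W\in\cA$ for at least $(1-\eps)k$ indices
$h$.
\end{lemma}

\begin{proof}
Put $\eta=\eps^2/3$. Failure of (G1) is a pattern on $r=1+2m(d-1)$ vertices.
By~\eqref{eq:convert} its density is at most $4^r/M$. Since $N$ is large in
terms of $m$, Lemma~\ref{lem:sample} applies with $f=\eta$. So we may assume
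that, under any embedding, each block fails (G1) in fewer than $\eta k$
coordinates.

For (G2), partition the leaves of the first star factor into sets of size
$m^2$. A \emph{bundle} is a collection of $m^2$ blocks that agree in
$i,j,I,J,a_4,\ldots,a_d$, and in which $a_3$ runs through one of these sets.
The bundles partition the blocks. The blocks of a bundle have the same $m^2$
vertices $z_{\alpha\beta}$ with $(\alpha,\beta)\in I\times J$, and they have
$m^2$ different vertices $u$. Let $\cA'$ be the pattern on these $2m^2$
vertices in which at least $\eta m^2$ of the blocks fail (G2).

Label the $2m^2$ vertices uniformly from $V$. The vectors $z_{\alpha\beta}$ are
linearly dependent with probability at most $2^{m^2}/M$. Given linearly
independent values for them, the matrices
$(\ip{z_{\alpha\beta}}{u})_{\alpha,\beta}$ for the different $u$ are
independent and uniform on $\F_2^{I\times J}$. By Hoeffding's inequality and a
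union bound over $I'$ and $J'$, each fails (G2) with probability at most
$\zeta=4^m\exp(-\eps^2m^2/8)$. Consequently,
\[
\mu(\cA')\le4^{m^2}\bigl(2^{m^2}/M+2^{m^2}\zeta^{\eta m^2}\bigr).
\]
Now $\zeta\to0$ as $m\to\infty$. Taking first $m$ and then $N$ large, we get
$2\mu(\cA')^\eta<2^{-2Km^2}\le p^{2Km^2}$. By Lemma~\ref{lem:sample}, we may
assume that, under any embedding, each bundle lies in $\cA'$ in fewer than
$\eta k$ coordinates.

Fix an embedding $\psi$. Among all pairs consisting of a block and a
coordinate $h$, a proportion at most $\eta$ fail (G1), and a proportion at most
$2\eta$ fail (G2). Since $3\eta=\eps^2$, Markov's inequality shows that for all
but at most $\eps k$ coordinates, at least a $(1-\eps)$-proportion of the
blocks are good. Each $\psi_h$ is a homomorphism of $H$, so
$\psi_h|_W\in\cA$ for these coordinates.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
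Let $G=G(\Gamma,K,n)$. By Lemma~\ref{lem:count}, we may apply
Lemma~\ref{lem:sample} to $\cA$ with $f=1-\eps$. With probability tending to
$1$, the graph $G$ has at least $\frac15n^{2-1/K}$ edges, and no injective map
$W\to[n]$ lies in $\cA$ in $(1-\eps)k$ or more coordinates. If the conclusion
of Lemma~\ref{lem:good} also holds, then $G$ is $H$-free. Thus
$\ex(n,H)=\Omega(n^{2-1/K})$.
\end{proof}

\section{Open sets in graphs of bounded degree}\label{sec:open}
We now prove Theorem~\ref{thm:open}. When degrees are bounded, each open set
lowers the density of extendable labellings only by a factor $1-\Theta(1/M)$,
and each $4$-cycle raises it by a factor of the same order. We choose $\Sigma$
so that the first effect is the larger one. The error terms must be linear in
$v(F)$, because $M$ may not depend on $F$.

It is enough to find $\eps$ for each $j\in\{2,3\}$ separately. Let $A$ and $B$
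be the colour classes of $F$ inherited from $H$. Let $\cO$ be a family of at
least $\theta v$ disjoint open $j$-subsets of $A$, where $v=v(F)$, and fix an
ordering of each set in $\cO$. Put $s=\lceil4\Delta^2/\theta\rceil$. Choose a
prime $q$ sufficiently large in terms of $\Delta$ and $\theta$, and then $N$
sufficiently large in terms of $\Delta$, $\theta$ and $q$. Take any set
$\Sigma\subseteq\F_q^*$ of size $s$, and let $\Gamma=\Gamma(q,N,\Sigma)$. None
of these choices depends on $F$ or $H$.

\subsection{An expansion for the density}
Let $\cR$ be the set of $\lambda\in(\F_q^*)^{j-1}$ for which
$\lambda_1\Sigma+\cdots+\lambda_{j-1}\Sigma$ is disjoint from $\Sigma$. An
equation $\sigma_j=\sum_{i<j}\lambda_i\sigma_i$ with all $\sigma_i\in\Sigma$
determines $\lambda_{j-1}$ from the other quantities. Hence
\begin{equation}\label{eq:R}
|\cR|\ge(q-1)^{j-1}-s^j(q-1)^{j-2}\ge q^{j-1}/2.
\end{equation}

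Give the vertices $a$ of $F$ independent uniform labels $x_a\in V$. A
\emph{test} is a pair $t=(\tau,\lambda)$ with
$\tau=(\tau_1,\ldots,\tau_j)\in\cO$ and $\lambda\in\cR$. Let $\mathbf 1_t$ be
the indicator of the event $x_{\tau_j}=\sum_{i<j}\lambda_ix_{\tau_i}$, which
has probability $1/M$. By Lemma~\ref{lem:forbidden}, a labelling that extends
to a homomorphism $H\to\Gamma$ has $\mathbf 1_t=0$ for every test $t$.

Let $\omega=\exp(2\pi\mathrm i/q)$ and
$c(\xi)=s^{-1}\sum_{\sigma\in\Sigma}\omega^{-\xi\sigma}$ for $\xi\in\F_q$. Then
$c(0)=1$ and $|c(\xi)|\le1$. For an edge $ab$ of $F$ and a test $t$, define
\[
U_{ab}=\sum_{\xi\in\F_q^*}c(\xi)\,\omega^{\xi\ip{x_a}{x_b}},\qquad
U_t=\frac{1/M-\mathbf 1_t}{1-1/M}.
\]
By Fourier inversion, the indicator of $\ip{x_a}{x_b}\in\Sigma$ equals
$\frac sq(1+U_{ab})$. Also $1-\mathbf 1_t=(1-1/M)(1+U_t)$. Call the edges of
$F$ and the tests \emph{elements}. The probability $Z$ that the labelling
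extends to a homomorphism $H\to\Gamma$ satisfies
\begin{equation}\label{eq:Z}
Z\le\Bigl(\frac sq\Bigr)^{e(F)}\Bigl(1-\frac1M\Bigr)^{|\cO||\cR|}\,
\E\prod_{f}(1+U_f),
\end{equation}
where the product is over all elements.

The vertices of a test $(\tau,\lambda)$ are the members of $\tau$. Two elements
\emph{meet} if they share a vertex, and a nonempty set $\gamma$ of elements is
\emph{connected} if it is connected under this relation. Put
$w(\gamma)=\E\prod_{f\in\gamma}U_f$. Different connected components of a set of
elements depend on disjoint sets of labels. Expanding the product
in~\eqref{eq:Z} therefore gives
\begin{equation}\label{eq:polymer}
\E\prod_f(1+U_f)\le\prod_{\gamma}\bigl(1+|w(\gamma)|\bigr)
\le\exp\Bigl(\sum_\gamma|w(\gamma)|\Bigr),
\end{equation}
where $\gamma$ ranges over all connected sets.

\subsection{Weights of connected sets}
Every vertex belongs to at most $D=\Delta+q^2$ elements.

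\begin{lemma}\label{lem:weights}
Let $\gamma$ be a connected set of elements.
\begin{enumerate}[(i)]
\item If $\gamma$ is a single test, then $w(\gamma)=0$.
\item If $\gamma$ is the edge set of a star, then $|w(\gamma)|=1/M$.
\item If $\gamma$ is the edge set of a $4$-cycle, then
$|w(\gamma)|\le q^2/(sM)+q^4/M^2$.
\item In every other case,
$|w(\gamma)|\le(4q)^{|\gamma|}M^{-\max\{2,\,|\gamma|/(\Delta D)\}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds because $\E\mathbf 1_t=1/M$. For the other parts, let $\gamma_1$
be the set of edges in $\gamma$ and $\gamma_2$ the set of tests. Given
$\xi:\gamma_1\to\F_q^*$ and $J\subseteq\gamma_2$, form a matrix $Q(\xi,J)$ over
$\F_q$ with rows indexed by $A$, as follows. For each $b\in B$ there is a
column with entry $\xi(ab)$ in row $a$ if $ab\in\gamma_1$, and zeros elsewhere.
For each $(\tau,\lambda)\in J$ there is a column with entries
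$\lambda_1,\ldots,\lambda_{j-1},-1$ in the rows $\tau_1,\ldots,\tau_j$, and
zeros elsewhere.

Averaging first over the labels of $B$ shows that
\[
\E\Bigl[\prod_{ab\in\gamma_1}\omega^{\xi(ab)\ip{x_a}{x_b}}
\prod_{t\in J}\mathbf 1_t\Bigr]
\]
is the probability that $(x_a)_{a\in A}$ satisfies the linear relation given by
every column. This probability is $M^{-\rank Q(\xi,J)}$. Therefore
\begin{equation}\label{eq:rank}
w(\gamma)=\Bigl(1-\frac1M\Bigr)^{-|\gamma_2|}
\sum_{J\subseteq\gamma_2}\sum_{\xi}(-1)^{|J|}M^{-\nu(\xi,J)}
\prod_{f\in\gamma_1}c(\xi(f)),
\end{equation}
where $\nu(\xi,J)=|\gamma_2\setminus J|+\rank Q(\xi,J)$.

For a star the rank is always $1$. Since $0\notin\Sigma$, we have
$\sum_{\xi\ne0}c(\xi)=-1$. Thus $w(\gamma)=(-1)^{|\gamma|}/M$, which
proves~(ii).

For a $4$-cycle, the terms of rank $2$ contribute at most $q^4/M^2$ in absolute
value. In a term of rank $1$, the second nonzero row is $\lambda$ times the
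first for some $\lambda\in\F_q^*$. These terms contribute
$M^{-1}\sum_{\lambda\ne0}(\rho_\lambda-1)^2$, where
\[
\rho_\lambda=\sum_{\xi\in\F_q}c(\xi)c(\lambda\xi)
=\frac q{s^2}\,\bigl|\{(\sigma,\sigma')\in\Sigma^2:
\sigma+\lambda\sigma'=0\}\bigr|.
\]
We have $0\le\rho_\lambda\le q/s$ and $\sum_{\lambda\ne0}\rho_\lambda=q$. Hence
$\sum_{\lambda\ne0}(\rho_\lambda-1)^2\le q^2/s-q-1$, and (iii) follows.

For (iv), the prefactor in~\eqref{eq:rank} is at most $2^{|\gamma_2|}$, and
there are at most $2^{|\gamma_2|}q^{|\gamma_1|}$ terms. It remains to bound
$\nu=\nu(\xi,J)$ from below. Write $Q=Q(\xi,J)$.

Each column of $Q$ has at most $\Delta$ nonzero entries, and each row has at
most $D$. The supports of a basis of columns cover all nonzero rows. So $Q$
has at most $\Delta D\rank Q$ nonzero entries. It has at least
$|\gamma_1|+|J|$ of them, and hence $\nu\ge|\gamma|/(\Delta D)$.

Finally, we show that $\nu\ge2$. Suppose first that $\gamma_2=\emptyset$. The
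support of a matrix of rank $1$ is a complete bipartite graph. As $F$ is
$K_{2,j}$-free, rank $1$ would make $\gamma$ a star or a $4$-cycle, and these
cases are excluded. Now suppose that $\gamma_2\ne\emptyset$, so that
$|\gamma|\ge2$. There is nothing to prove if $|\gamma_2\setminus J|\ge2$. If
$|\gamma_2\setminus J|=1$, then $Q\ne0$, so $\nu\ge2$. If $J=\gamma_2$, then $Q$
contains the column of a test and at least one other nonzero column. Columns of
distinct tests are not proportional. Nor is the column of a test
$(\tau,\lambda)$ proportional to the column of a vertex $b\in B$, because
$\tau$ has no common neighbour in $F$. Thus $\rank Q\ge2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:open}]
The graph $F$ contains at most $2^\Delta v$ stars. It contains no $4$-cycle if
$j=2$, and at most $\Delta^2v$ of them if $j=3$. By the choice of $s$, the sets
in parts (i)--(iii) of Lemma~\ref{lem:weights} contribute at most
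\[
\frac vM\Bigl(2^\Delta+\frac{\theta q^{j-1}}4\Bigr)+\frac{\Delta^2q^4v}{M^2}
\]
to $\sum_\gamma|w(\gamma)|$.

There are at most $Dv$ elements, and each meets at most $3D$ others. A
connected set of size $m$ can be traversed by a walk with fewer than $2m$
steps, so there are at most $Dv(3D)^{2m}$ such sets. The sets in part~(iv)
therefore contribute at most
\[
Dv\sum_{m\ge1}(36qD^2)^mM^{-\max\{2,\,m/(\Delta D)\}}\le\frac{Cv}{M^2},
\]
provided that $M$ is large, where $C$ depends only on $\Delta$ and $q$. Indeed,
there are boundedly many terms with $m\le4\Delta D$, and for larger $m$ we have
$M^{-m/(\Delta D)}\le M^{-2}M^{-m/(2\Delta D)}$.

By~\eqref{eq:R}, $|\cO||\cR|\ge\theta vq^{j-1}/2$. Combining these estimates
with \eqref{eq:Z} and~\eqref{eq:polymer} gives
\[
Z\le\Bigl(\frac sq\Bigr)^{e(F)}
\exp\Bigl(-\frac vM\Bigl(\frac{\theta q^{j-1}}4-2^\Delta
-\frac{C+\Delta^2q^4}{M}\Bigr)\Bigr)
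\le p^{e(F)}\exp(-3v/M),
\]
by the choice of $q$ and $N$, and because $s/q\le p$.

Let $\cA$ be the pattern on $V(F)$ consisting of the maps that extend to a
homomorphism $H\to\Gamma$. Since $M/(M-1)\le\exp(2/M)$, \eqref{eq:convert}
gives $\mu(\cA)\le p^{e(F)}\exp(-v/M)$. Choose $\eps>0$ with
$p^\eps>\exp(-1/M)$; this choice does not depend on $F$ or $H$. With
$K=e(F)/v+\eps$ we then have $\mu(\cA)<p^{Kv}$.

If $K\ge1$, apply Lemma~\ref{lem:sample} with $f=1$. The restriction to $V(F)$
of an embedding of $H$ would lie in $\cA$ in all $k$ coordinates. So, with
probability tending to $1$, the graph $G(\Gamma,K,n)$ is $H$-free and has at
least $\frac15n^{2-1/K}$ edges. If $K<1$, the required bound is witnessed by a
maximum matching, which is $H$-free because $H$ has a vertex of degree at least
two.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Products of trees with many leaves}

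\begin{proof}[Proof of Theorem~\ref{thm:leaves}]
We may assume that $n_0\ge3$ and that the first three factors have many leaves.
The graph $H$ has maximum degree at most $dD$. Two distinct vertices with a
common neighbour differ in one or two coordinates, and they have one or two
common neighbours, respectively. So $H$ is $K_{2,3}$-free. A factor with $t$
vertices contributes $(1-1/t)v(H)$ edges, and hence
$e(H)\ge(d-d/n_0)v(H)$.

Let $X$ be the set of vertices whose first three coordinates are all leaves,
and let $F=H-X$. Then $|X|\ge\theta^3v(H)$. Exactly $3|X|$ edges in the first
three directions meet $X$. The other edges meeting $X$ lie inside $X$, and
there are at most $(d-3)|X|$ of them. Therefore
\[
e(F)\ge e(H)-d|X|\ge d\,v(F)-\frac d{n_0}v(H).
\]
At least a $1/(D+1)$-proportion of the vertices of the first factor are not
leaves, so $v(F)\ge v(H)/(D+1)$. It follows that
\[
\frac{e(F)}{v(F)}\ge d-\frac{d(D+1)}{n_0}.
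\]

For $x\in X$, let $\tau_x$ consist of the three neighbours of $x$ in the first
three directions. These vertices lie in $F$. Since $H$ is $K_{2,3}$-free, $x$
is their only common neighbour, so $\tau_x$ is open. At least half of the sets
$\tau_x$ lie in one colour class, and each vertex belongs to at most $D$ of
them. A greedy choice gives at least $|X|/(6D)\ge\theta^3v(F)/(6D)$ pairwise
disjoint open triples in one colour class.

Let $\eps_0$ be given by Theorem~\ref{thm:open} for the parameters $dD$ and
$\theta^3/(6D)$, and take $n_0\ge2d(D+1)/\eps_0$. Then
$\ex(n,H)=\Omega(n^{2-1/(d+\eps_0/2)})$, as required.
\end{proof}

\begin{remark}
The argument needs three factors. If one deletes from a product of two trees
the vertices whose coordinates are both leaves, then the two neighbours of a
deleted vertex still have a common neighbour. This is the vertex that the star
flip of~\cite{WY2026} duplicates.
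\end{remark}

\subsection{A counterexample of maximum degree five}

\begin{proof}[Proof of Corollary~\ref{cor:five}]
Put $g_i=1$ for even $i$ and $g_i=2$ for odd $i$. Let $F$ have vertex set
$\{0,\ldots,h\}\times\mathbb Z_7$, and for $i<h$ join $(i,a)$ to $(i+1,a)$ and
to $(i+1,a+g_i)$. Obtain $H$ from $F$ by adding, for each even $i\le h$, one
new vertex adjacent to $(i,0)$ and $(i,3)$. For $h\ge3$, the graph $H$ is
bipartite and has maximum degree five. Listing the layers of $F$ in order,
followed by the new vertices, shows that $H$ is $2$-degenerate.

Distinct vertices $(i,a)$ and $(i,a')$ have at most one common neighbour in
each adjacent layer. They can have one in the next layer only if
$a-a'=\pm g_i$, and one in the previous layer only if $a-a'=\pm g_{i-1}$. The
sets $\{\pm1\}$, $\{\pm2\}$ and $\{\pm3\}$ are pairwise disjoint modulo $7$. So
two vertices in the same layer have at most one common neighbour in $F$, and
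$(i,0)$ and $(i,3)$ have none. Any $4$-cycle in $F$ would have two opposite
vertices in the same layer. Hence $F$ is $C_4$-free, and so is $H$.

The pairs $\{(i,0),(i,3)\}$ with $i$ even are disjoint and open, and they lie
in one colour class. There are at least $v(F)/14$ of them, and
$e(F)/v(F)=2-2/(h+1)$. Let $\eps_0$ be given by Theorem~\ref{thm:open} for
$\Delta=4$ and $\theta=1/14$. If $h+1\ge4/\eps_0$, then
$\ex(n,H)=\Omega(n^{2-1/(2+\eps_0/2)})$, and this exponent exceeds $3/2$.
\end{proof}

\end{document}
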